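\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\dbar}{\bar\partial}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\B}{{\mathbb B}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\h}{{\mathbb H}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cd}{{\mathcal D}}
\newcommand{\cg}{{\mathcal G}}
\newcommand{\cp}{{\mathcal P}}
\newcommand{\cs}{{\mathcal S}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Dom}{Dom}

\begin{document}

\title[The Lu Qi-Keng Problem]{The Lu Qi-Keng Problem for Multiply Connected Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32A25, 30C40, 32W05}

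\begin{abstract}
The Lu Qi-Keng problem is solved for arbitrary plane domains: the Bergman kernel is zero-free if and only if the domain is conformally a disc with a closed polar set removed. This answers a question of Boas. We also find a topological obstruction in every dimension. If a smoothly bounded, pseudoconvex domain of finite type in $\C^n$ has a zero-free Bergman kernel, then its first homology group is finite and of odd order.
\end{abstract}

\maketitle

\section{Introduction}

A domain $\Omega\subset\C^n$ is called a \emph{Lu Qi-Keng domain} if its Bergman kernel $\B_\Omega$ has no zeroes on $\Omega\times\Omega$. The problem of deciding which domains have this property goes back to \cite{Lu66}. This paper concerns the extent to which the topology of $\Omega$ forces the kernel to vanish. We have two main results, the first of which settles the problem for domains in $\C$. Write $\Ch$ for the Riemann sphere.

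\begin{theorem}\label{T:plane}
A domain $\Omega\subset\C$ is a Lu Qi-Keng domain if and only if $\Omega=G\setminus Z$, where $G\subset\Ch$ is biholomorphic to the unit disc and $Z$ is a relatively closed polar subset of $G$.
\end{theorem}

\begin{theorem}\label{T:finitetype}
Let $\Omega\subset\C^n$ be a smoothly bounded, pseudoconvex domain of finite type. If $H^1(\Omega;\Z_2)\ne0$, then $\B_\Omega$ has zeroes. Equivalently, if $\Omega$ is a Lu Qi-Keng domain, then $H_1(\Omega;\Z)$ is a finite group of odd order.
\end{theorem}

In particular, the Bergman kernel vanishes somewhere on every smoothly bounded, strongly pseudoconvex domain with positive first Betti number.

The first kernels with zeroes were found on annuli, by Skwarczy\'nski \cite{Skw69} and Rosenthal \cite{Ros69}. In 1976, Suita and Yamada \cite{SY76} showed that the kernel has zeroes on every finite bordered Riemann surface that is not simply connected. This gives Theorem \ref{T:plane} for finitely connected domains. The infinitely connected case is Problem 1 in the survey of Boas \cite{Boas00}. It does not follow by exhaustion, because the zeroes of the approximating kernels may escape to the boundary, as they do when annuli exhaust the punctured disc.

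For $n\ge2$, no topological condition guarantees a zero-free kernel. Topologically trivial domains can have zeroes \cite{Boas86}, as can convex domains \cite{BFS99} and, in a suitable sense, most domains of holomorphy \cite{Boas96}. The known examples rest on symmetry, explicit formulas or approximation. To our knowledge, Theorem \ref{T:finitetype} is the first extension of the Suita--Yamada obstruction to a general class of domains in several variables.

Some assumption on the boundary is needed, as the generalized Hartogs triangles $\h_\gamma=\{|z_1|^\gamma<|z_2|<1\}$ show. Each has the homotopy type of a circle. Edholm \cite{Edh16} proved that the kernel of $\h_k$ has zeroes for integers $k\ge2$, while that of $\h_{1/k}$ has none. After further work in \cite{EM17}, \cite{EMat25}, \cite{DF26}, the remaining exponents were settled by Fu \cite{Fu26}. Our method does allow singular and infinite type boundary points, provided they do not carry the cohomology class in question. Subelliptic boundary points are defined in section \ref{SS:subelliptic}, and include all smooth points of finite type.

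\begin{theorem}\label{T:general}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain, and let $\Sigma$ be the set of boundary points that are not subelliptic. Let $U$ be an open neighborhood of $\overline\Omega$, and assume that $U$ is pseudoconvex or that $b\Omega$ is smooth. If a class in $H^1(U;\Z_2)$ is non-zero on $\Omega$ and zero on some neighborhood of $\Sigma$, then $\B_\Omega$ has zeroes.
\end{theorem}

All three theorems come from one observation. A zero-free kernel gives an $L^1$ reproducing formula for products of two Bergman functions. Applied to squares of two-valued functions, this formula shows that the Bergman kernel $K$ of a connected double cover satisfies $K(\sigma x,x)>0$, where $\sigma$ interchanges the sheets. In the plane, this inequality makes a certain function superharmonic, although it decays like the square of a Green function. In $\C^n$, it contradicts the Lefschetz identity $\int K(\sigma x,x)=0$. For strongly pseudoconvex domains, identities of this kind are due to Donnelly and Fefferman \cite{DF86}. We give a direct proof of the version needed here.

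\section{Preliminaries}

\subsection{Bergman kernels and double covers}\label{SS:covers}

Let $A^p(\Omega)$ be the space of holomorphic functions in $L^p(\Omega,dV)$, where $dV$ is Lebesgue measure. We drop the subscript from $\B_\Omega$ when possible and set $\B_w:=\B(\cdot,w)$, so that $f(w)=\langle f,\B_w\rangle$ for $f\in A^2(\Omega)$. By the identity theorem, the functions $\B_w$ with $w$ in any non-empty open set span a dense subspace of $A^2(\Omega)$. The transformation law for the kernel shows that the Lu Qi-Keng property is biholomorphically invariant. Define
\[
\cp(\Omega):=\text{the closed linear span in $A^1(\Omega)$ of }\{fg: f,g\in A^2(\Omega)\}.
\]

Classes in $H^1(\Omega;\Z_2)$ correspond to unbranched double covers $\varpi:X\to\Omega$, and $X$ is connected exactly when the class is non-zero. Let $\sigma$ be the non-trivial deck transformation. Call a function on $X$ \emph{even} if $f\circ\sigma=f$ and \emph{odd} if $f\circ\sigma=-f$. Even functions are identified with functions on $\Omega$.

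Give $X$ the measure $dm:=\frac12\varpi^*dV$. Then $A^2(X,m)$ is the orthogonal sum of $A^2(\Omega)$ and the subspace $A^2_-$ of odd functions. Let $K$ and $K^-$ be the reproducing kernels of $A^2(X,m)$ and $A^2_-$. We have $K(x,y)=\B(\varpi x,\varpi y)+K^-(x,y)$, and so
\begin{equation}\label{E:nu}
\nu(x):=K(\sigma x,x)=\B(\varpi x,\varpi x)-K^-(x,x)
\end{equation}
is a real-valued function on $X$.

\subsection{Potential theory in the plane}

We use the following classical facts.

\begin{enumerate}
\item[(P1)] A relatively closed polar subset of a plane domain does not disconnect it, and is removable for square-integrable holomorphic functions \cite{Ran95}, \cite{Car67}.

\item[(P2)] Every non-polar compact set in $\C$ carries a probability measure of finite logarithmic energy. If $\mu_1,\mu_2$ are two such measures, then $z\mapsto\int(z-\zeta)^{-1}d(\mu_1-\mu_2)(\zeta)$ lies in $L^2(\C)$, since its squared norm is a multiple of the energy of $\mu_1-\mu_2$ \cite{Lan72}.

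\item[(P3)] A domain $X\subset\C$ with non-polar complement has a symmetric Green function $g>0$. The function $g(\cdot,y)$ is bounded away from its pole, and tends to $0$ at all points of $bX$ outside a polar set. On a bounded open set, the maximum principle for subharmonic functions that are bounded above permits a polar exceptional set of boundary points \cite{Ran95}.

\item[(P4)] For such a domain, $\B_X(x,y)=-\frac2\pi\,\partial_x\partial_{\bar y}\,g(x,y)$ when $x\ne y$. This is Schiffer's formula \cite{Sch46}. It passes from smoothly bounded domains to general ones by exhaustion.

\item[(P5)] If $G\subset\C$ is open and has infinite complement, the rational functions that are integrable over $\C$ and have no poles in $G$ are dense in $A^1(G)$. This is Bers's approximation theorem \cite{Bers65}; see also \cite[Chapter 3]{GL00}.
\end{enumerate}

\subsection{Subelliptic boundary points}\label{SS:subelliptic}

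Let $\Omega\subset\C^n$ be bounded and pseudoconvex. Call $p\in b\Omega$ \emph{subelliptic} if there are a ball centered at $p$ and constants $\varepsilon,C>0$ such that
\begin{equation}\label{E:subelliptic}
\norm{u}_{W^\varepsilon(\C^n)}\le C\big(\norm{\dbar u}+\norm{\dbar^*u}+\norm u\big)
\end{equation}
for every $(0,q)$-form $u\in\Dom\dbar\cap\Dom\dbar^*$ on $\Omega$, $1\le q\le n$, that vanishes outside the ball. On the left, $u$ is extended by zero. Where the boundary is Lipschitz and $\varepsilon<\frac12$, extension by zero is bounded in the Sobolev space $W^\varepsilon$, so this is the usual subelliptic estimate. Near interior points (\ref{E:subelliptic}) holds by ellipticity.

The set $\Sigma$ of boundary points that are not subelliptic is compact. By Catlin's theorem \cite{Cat87}, it contains no smooth point of finite type. Throughout, smooth means $C^\infty$, and $\cs_p$ denotes the Schatten class of exponent $p$.

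\section{A Reproducing Formula for Products and Existence of Zeroes}

The first lemma holds on any domain. The unimodular factor in it is familiar from dual extremal problems. A related use of zero-free kernels, to compare $L^p$ extremal problems on simply connected domains, appears in \cite[Proposition 3.3]{CZ22}. The difficulty here is that $fg/\B_a$ is not known to be square-integrable.

\begin{lemma}\label{L:product}
Let $\Omega\subset\C^n$ be a Lu Qi-Keng domain. For all $a\in\Omega$ and $q\in\cp(\Omega)$,
\begin{equation}\label{E:product}
\int_\Omega q\,\frac{\overline{\B_a}}{\B_a}\,dV=\frac{q(a)}{\B(a,a)}.
\end{equation}
\end{lemma}

\begin{proof}
Choose balls $\Delta_1\Subset\Delta_2\Subset\Omega$ centered at $a$, and put $M(z):=\sup_{b\in\Delta_1}|\B(z,b)|$. The sub-mean value inequality gives $M(z)^2\le C\int_{\Delta_2}|\B(z,b)|^2\,dV(b)$. Hence
\[
\int_\Omega M^2\,dV\le C\int_{\Delta_2}\B(b,b)\,dV(b)<\infty.
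\]
Because the kernel has no zeroes, for each $z\in\Omega$ the function
\[
u_z(b):=\log\frac{M(z)}{|\B(z,b)|}
\]
is harmonic and non-negative on $\Delta_1$. By Harnack's inequality there is a smaller ball $\Delta_0$ centered at $a$, \emph{independent of $z$}, on which $u_z\ge\frac12u_z(a)$. For $b,c\in\Delta_0$ we obtain
\[
\left|\frac{\B_b(z)\B_c(z)}{\B_a(z)}\right|=M(z)\,e^{u_z(a)-u_z(b)-u_z(c)}\le M(z).
\]
Thus $\B_b\B_c/\B_a\in A^2(\Omega)$. Pairing this function with $\B_a$ gives (\ref{E:product}) for $q=\B_b\B_c$. The $\B_b$ with $b\in\Delta_0$ span a dense subspace of $A^2(\Omega)$, so their products span a dense subspace of $\cp(\Omega)$. Finally, both sides of (\ref{E:product}) are continuous on $A^1(\Omega)$.
\end{proof}

\begin{lemma}\label{L:positive}
Let $X$ be a connected double cover of a Lu Qi-Keng domain $\Omega$. Suppose that $f^2\in\cp(\Omega)$ for every $f\in A^2_-$. Then $\nu>0$ on $X$.
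\end{lemma}

\begin{proof}
Fix $x\in X$ and let $a=\varpi x$. By (\ref{E:nu}) we may assume $K^-(x,x)>0$. The odd function $f:=K^-(\cdot,x)/\sqrt{K^-(x,x)}$ has norm one, and $f(x)^2=K^-(x,x)$. Lemma \ref{L:product} gives
\[
\frac{K^-(x,x)}{\B(a,a)}=\int_\Omega f^2\,\frac{\overline{\B_a}}{\B_a}\,dV\le\int_\Omega|f|^2\,dV=1.
\]
If equality held, then $f^2\overline{\B_a}/\B_a=|f|^2$ everywhere, so $(f/\B_a)^2\ge0$. The holomorphic function $f/\B_a$ would be real-valued on the connected manifold $X$, hence constant. This is impossible, since it is odd and not identically zero.
\end{proof}

\subsection{Proof of Theorem \ref{T:plane}}

In the plane, the hypothesis of Lemma \ref{L:positive} holds as soon as the removable part of the boundary has been filled in.

\begin{lemma}\label{L:dense}
Let $G\subset\C$ be a domain and $E:=\Ch\setminus G$. Suppose every neighborhood of every point of $E$ meets $E$ in a non-polar set. Then $\cp(G)=A^1(G)$.
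\end{lemma}

\begin{proof}
For a quadruple $\zeta=(\zeta_1,\dots,\zeta_4)$ of distinct points in $E\cap\C$, let
\[
q_\zeta(z):=\Big(\frac1{z-\zeta_1}-\frac1{z-\zeta_2}\Big)\Big(\frac1{z-\zeta_3}-\frac1{z-\zeta_4}\Big)
=\frac{(\zeta_1-\zeta_2)(\zeta_3-\zeta_4)}{\prod_{j=1}^4(z-\zeta_j)}.
\]
The map $\zeta\mapsto q_\zeta\in L^1(\C)$ is continuous. Fix one such quadruple $p$. For small $\varepsilon>0$, choose probability measures $\mu_j$ of finite energy on $E\cap\{|z-p_j|\le\varepsilon\}$. By (P2),
\[
\int q_\zeta(z)\,d\mu_1(\zeta_1)\cdots d\mu_4(\zeta_4)
=\int\frac{d(\mu_1-\mu_2)(t)}{z-t}\cdot\int\frac{d(\mu_3-\mu_4)(t)}{z-t}
\]
is a product of two functions in $A^2(G)$. It tends to $q_p$ in $L^1$ as $\varepsilon\to0$, so $q_p\in\cp(G)$.

Now let $r(z):=\prod_{j=1}^3(z-p_j)^{-1}$. The point $\infty$ is not isolated in $E$, so we may let $p_4\to\infty$ within $E$. Since $zr(z)=O(|z|^{-2})$,
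\[
\int_\C\Big|\frac{-p_4\,r(z)}{z-p_4}-r(z)\Big|\,dV=\int_\C\frac{|z\,r(z)|}{|z-p_4|}\,dV=O\Big(\frac{\log|p_4|}{|p_4|}\Big).
\]
Therefore $r\in\cp(G)$. A rational function that is integrable over $\C$ has simple poles and is $O(|z|^{-3})$ at infinity. If its poles lie in $E$, it is a linear combination of functions of the form $r$. The lemma now follows from (P5).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:plane}]
Suppose $\Omega=G\setminus Z$ as in the statement. After a M\"obius transformation, $G\subset\C$. By (P1), $\B_\Omega$ is the restriction of $\B_G$, which has no zeroes.

Conversely, let $\Omega$ be a Lu Qi-Keng domain.

\smallskip
\textbf{1. Filling in the polar part of the complement.} Let $E$ be the set of points all of whose neighborhoods meet $\Ch\setminus\Omega$ in a non-polar set. Then $E$ is compact. The rest of $\Ch\setminus\Omega$, which we call $Z$, is a countable union of polar sets and so is polar. Since $A^2(\Omega)\ne\{0\}=A^2(\C)$, (P1) shows that $E\neq\emptyset$. After a M\"obius transformation, $\infty\in E$. Then $G:=\Ch\setminus E=\Omega\cup Z$ is a plane domain satisfying the hypothesis of Lemma \ref{L:dense}, and $\B_G$ extends $\B_\Omega$.

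We claim that $G$ is also a Lu Qi-Keng domain. A zero of a non-trivial function in $A^2(G)$ can be divided out, so $\B_G(\cdot,w)\not\equiv0$ for every $w\in G$. Approximating $w$ by points of $\Omega$, we see from Hurwitz's theorem that $\B_G$ has no zeroes on $\Omega\times G$. By symmetry it has none on $G\times\Omega$, and a second use of Hurwitz's theorem proves the claim.

If $E$ is connected, the Riemann mapping theorem finishes the proof. Suppose $E$ has exactly two components. Neither is a point, because $E$ has no isolated points. So $G$ is biholomorphic to an annulus $\{r<|z|<1\}$ with $r>0$, whose kernel has zeroes \cite{Ros69}. It remains to exclude the case of three or more components. In that case $E$ is a disjoint union of three non-empty compact sets $E_0,E_1,E_\infty$, and we may assume $0\in E_0$ and $\infty\in E_\infty$.

\smallskip
\textbf{2. A superharmonic function on a double cover.} Let
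\[
X:=\{x\in\C:x^2\in G\},\qquad \varpi x=x^2,\qquad \sigma x=-x.
\]
Since $E_0$ is a compact subset of the open set $G\cup E_0$, some cycle in $G$ has winding number one about each point of $E_0$. Thus some closed curve in $G$ has odd winding number about $0$, and $X$ is connected. Lemmas \ref{L:positive} and \ref{L:dense} give $\nu>0$.

Let $\B_X$ be the Bergman kernel of the plane domain $X$ with respect to $dV$. Since $dm=2|x|^2dV$, we have $K(x,y)=\B_X(x,y)/(2x\bar y)$, and hence $\B_X(-x,x)=-2|x|^2\nu(x)$. Let $g$ be the Green function of $X$ and define
\[
s(x):=g(-x,x).
\]
This function is smooth and positive on $X$. As $g$ is harmonic in each variable off the diagonal, only the mixed derivatives contribute to the Laplacian of $s$. By (P4),
\[
\frac{\partial^2s}{\partial x\,\partial\bar x}=\pi\operatorname{Re}\B_X(-x,x)=-2\pi|x|^2\nu(x)<0.
\]
So $s$ is superharmonic.

\smallskip
\textbf{3. Decay near $E_1$.} Every component of $\Ch\setminus E_1$ contains points arbitrarily close to $E_1$, and therefore meets $G$. It follows that $\Ch\setminus E_1$ is connected, so it contains a simple arc from $0$ to $\infty$. Choose a branch of the square root off this arc, and let $F$ be the image of $E_1$. Then $F$ is a non-polar compact set, is relatively open in $\Ch\setminus X$, and is disjoint from $-F$. Choose a bounded open set $W\supset F$ so small that
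\[
\overline W\cap(-\overline W)=\emptyset,\qquad \overline W\setminus F\subset X,
\]
and put $V:=W\setminus F$. Note that $bW$ is a compact subset of $X$. From (P3) we obtain the following comparison principle.

\begin{itemize}
\item[$(*)$] Let $y\in X\setminus\overline W$. If $h\ge0$ is continuous on $V\cup bW$ and superharmonic on $V$, and $g(\cdot,y)\le h$ on $bW$, then $g(\cdot,y)\le h$ on $V$.
\end{itemize}

Fix $x_0\in X\setminus\overline W$ and let $u:=g(\cdot,x_0)$. By compactness, there is a constant $C$ such that
\begin{equation}\label{E:comparison}
u(x)\le Cs(x),\qquad g(x,-y)\le Cu(x)u(y)
\end{equation}
for all $x,y\in bW$. By $(*)$, the first inequality holds for $x\in V$, and the second holds for $x\in V$ and $y\in bW$. Since $g(x,-y)=g(y,-x)$, we may fix $x\in V$ and apply $(*)$ in the variable $y$. Thus (\ref{E:comparison}) holds for all $x,y\in V$. Taking $y=x$ gives
\[
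u\le Cs\le C^2u^2\qquad\text{on }V,
\]
so $u\ge C^{-2}$ on $V$. But $bF$ has the same capacity as $F$ and is contained in $bV\cap bX$. By (P3), $u$ tends to $0$ at some point of $bF$. This contradiction completes the proof.
\end{proof}

\subsection{Proofs of Theorems \ref{T:finitetype} and \ref{T:general}}\label{SS:higher}

Assume the hypotheses of Theorem \ref{T:general}. Let $\varpi:Y\to U$ be the double cover defined by the given class. Then $X:=\varpi^{-1}(\Omega)$ is connected and has compact closure $\overline X$ in $Y$. The role of Lemma \ref{L:dense} is now played by a standard Koszul complex argument.

\begin{lemma}\label{L:generators}
There are bounded, odd holomorphic functions $\varphi_1,\dots,\varphi_N$ and $\psi_1,\dots,\psi_N$ on $X$ with $\sum_l\varphi_l\psi_l=1$.
\end{lemma}

\begin{proof}
If $U$ is pseudoconvex, there is a smoothly bounded pseudoconvex domain $\Omega'$ with $\Omega\subset\Omega'\Subset U$, and it is enough to work over $\Omega'$. So we may assume $b\Omega$ is smooth. Then $\overline X$ has smooth pseudoconvex boundary and carries the strictly plurisubharmonic function $|\varpi|^2$. By Kohn's global regularity theorem \cite{Kohn73}, \cite{Kohn77}, every $\dbar$-closed $(0,q)$-form that is smooth on $\overline X$, $q\ge1$, is $\dbar$ of a form smooth on $\overline X$. All functions and forms in this proof are smooth on $\overline X$.

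Let $f=(f_1,\dots,f_k)$ be holomorphic with zero set $Z_f\subset\overline X$. Let $\iota$ be contraction with $f$ on the exterior algebra $\Lambda\C^k$. Acting on the values of $\Lambda\C^k$-valued forms, it commutes with $\dbar$. We claim that if such a $(0,q)$-form $\alpha$ vanishes near $Z_f$ and $\dbar\alpha=\iota\alpha=0$, then $\alpha=\iota\beta$ with $\dbar\beta=0$.

Indeed, $\beta_0:=|f|^{-2}\bar f\wedge\alpha$ satisfies $\iota\beta_0=\alpha$, which settles the case $q=n$. For smaller $q$, descending induction applied to $\dbar\beta_0$ gives $\dbar\beta_0=\iota\gamma$ with $\dbar\gamma=0$. Write $\gamma=\dbar\eta$ and take $\beta:=\beta_0-\iota\eta$. This proves the claim. In particular, a scalar $\dbar$-closed form vanishing near $Z_f$ can be written as $\sum f_j\beta_j$ with each $\dbar\beta_j=0$.

Fix $x\in\overline X$ and take $f:=\varpi-\varpi(x)$, so that $Z_f=\{x,\sigma x\}$. Let $\theta$ be a smooth function equal to $1$ near $x$ and to $-1$ near $\sigma x$. The claim and Kohn's theorem give $\dbar\theta=\sum f_j\dbar v_j$. Then $\theta-\sum f_jv_j$ is holomorphic, and its odd part equals $1$ at $x$. By compactness, there are odd holomorphic functions $\varphi_1,\dots,\varphi_N$ with no common zero on $\overline X$. The claim, with $f=(\varphi_1,\dots,\varphi_N)$ and $\alpha=1$, gives holomorphic $\psi_l$ with $\sum\varphi_l\psi_l=1$. Taking the even part of this identity replaces each $\psi_l$ by its odd part.
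\end{proof}

The other ingredient is the Lefschetz identity. Its proof does not involve the zeroes of $\B_\Omega$, and is given in section \ref{S:Lefschetz}.

\begin{lemma}\label{L:Lefschetz}
The function $\nu$ is integrable on $X$, and $\int_X\nu\,dm=0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T:general}]
If $f\in A^2_-$, then $\varphi_lf$ and $\psi_lf$ are even and square-integrable. Hence
\[
f^2=\sum_l(\varphi_lf)(\psi_lf)\in\cp(\Omega).
\]
If $\B_\Omega$ had no zeroes, Lemma \ref{L:positive} would give $\nu>0$, contrary to Lemma \ref{L:Lefschetz}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:finitetype}]
By Catlin's theorem, $\Sigma$ is empty. Let $U$ be the union of $\Omega$ and a thin tubular neighborhood of $b\Omega$. The inclusion $\Omega\subset U$ is a homotopy equivalence, so Theorem \ref{T:general} applies to any non-zero class in $H^1(\Omega;\Z_2)$. The second formulation follows because $H_1(\Omega;\Z)$ is finitely generated and $H^1(\Omega;\Z_2)=\operatorname{Hom}(H_1(\Omega;\Z),\Z_2)$.
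\end{proof}

\section{Consequences of the Main Theorems}

\subsection{Plane domains}

For many domains, Theorem \ref{T:plane} can be applied without any mention of capacity.

\begin{corollary}
If $\Omega\subset\C$ is a Lu Qi-Keng domain, then exactly one component of $\Ch\setminus\Omega$ contains more than one point. A bounded plane domain that equals the interior of its closure is a Lu Qi-Keng domain if and only if it is simply connected.
\end{corollary}

\begin{proof}
Write $\Omega=G\setminus Z$ as in Theorem \ref{T:plane}. The set $\Ch\setminus G$ is a non-degenerate continuum, while the polar set $Z$ contains no such continuum. This proves the first statement. The second follows from $\Omega\subset G\subset\overline\Omega$.
\end{proof}

For example, the kernel has zeroes on the complement of any Cantor set of positive capacity. It also has zeroes on any domain obtained from the punctured unit disc by deleting a sequence of disjoint closed discs that converge to the origin.

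\subsection{Infinite type points and corners}

\begin{corollary}
Let $\Omega\subset\C^n$ be a Lu Qi-Keng domain of one of the following kinds:
\begin{enumerate}
\item[(a)] a smoothly bounded pseudoconvex domain whose set of infinite type points is totally disconnected;
\item[(b)] a finite intersection of smoothly bounded, strongly pseudoconvex domains whose boundaries meet transversally.
\end{enumerate}
Then $H^1(\Omega;\Z_2)=0$.
\end{corollary}

\begin{proof}
In both cases $b\Omega$ is Lipschitz, so every class in $H^1(\Omega;\Z_2)$ extends to a neighborhood of $\overline\Omega$. In case (a), the compact set $\Sigma$ is totally disconnected. It is therefore covered by finitely many disjoint open sets of arbitrarily small diameter, and the class vanishes on their union. In case (b), $\overline\Omega$ has a basis of pseudoconvex neighborhoods, and every boundary point is subelliptic by \cite{MS98} or \cite{Str97}. Now apply Theorem \ref{T:general}.
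\end{proof}

\subsection{The role of the hypotheses}

The thin Hartogs triangles are pseudoconvex Lu Qi-Keng domains with first homology $\Z$, so Theorem \ref{T:finitetype} fails for general bounded pseudoconvex domains. Theorem \ref{T:general} does not apply to them, since the double cover defined by $\sqrt{z_2}$ does not extend across the boundary singularity at the origin. The next corollary shows that their kernels acquire zeroes under every approximation from inside by finite type domains.

\begin{corollary}
Let $k\in\Z^+$. No smoothly bounded, pseudoconvex domain of finite type in $\h_{1/k}$ that contains the circle $\{z_1=0,\ |z_2|=\frac12\}$ is a Lu Qi-Keng domain.
\end{corollary}

\begin{proof}
On such a domain, the winding number of $z_2$ modulo $2$ defines a non-zero class in $H^1(\,\cdot\,;\Z_2)$.
\end{proof}

\begin{remark}
Pseudoconvexity cannot be omitted either. Let $\Delta$ be the unit ball in $\C^n$, $n\ge2$, with kernel $\B$. Let $L\subset\{|z|<\frac12\}$ be a thin closed tubular neighborhood of a round sphere of real dimension $2n-2$. Then $\Omega:=\Delta\setminus L$ is smoothly bounded and $H_1(\Omega;\Z)=\Z$. By Hartogs's theorem, $A^2(\Omega)$ is $A^2(\Delta)$ with the inner product $\langle(I-T)f,g\rangle$, where $\langle Tf,g\rangle=\int_Lf\bar g\,dV$. Therefore
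\[
|\B_\Omega(z,w)-\B(z,w)|=|\langle T(I-T)^{-1}\B_w,\B_z\rangle|
\le\frac{\norm{\B_w}_{L^2(L)}\norm{\B_z}_{L^2(L)}}{1-\norm T}.
\]
The right side tends to $0$ uniformly on $\Omega\times\Omega$ with the volume of $L$. Since $|\B|$ is bounded below by a positive constant, $\Omega$ is a Lu Qi-Keng domain when $L$ is thin enough.
\end{remark}

\begin{remark}
Two questions are left open. We do not know whether Theorem \ref{T:finitetype} holds for all smoothly bounded pseudoconvex domains. Only Lemma \ref{L:Lefschetz} is missing there. We also do not know whether a strongly pseudoconvex Lu Qi-Keng domain must be simply connected, since Lemma \ref{L:positive} uses in an essential way that the cover has two sheets.
\end{remark}

\section{Proof of Lemma \ref{L:Lefschetz}}\label{S:Lefschetz}

We keep the notation of section \ref{SS:higher}. The plan is to express $\int\nu$ and $-\int\nu$ as the two iterated integrals of one function on $X\times X$. Two lemmas are needed to justify changing the order of integration.

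Pull back the Euclidean metric to $X$, and consider the self-adjoint operator
\[
\cd:=\dbar+\dbar^*\quad\text{on}\quad\bigoplus_{q=0}^nL^2_{0,q}(X),\qquad \Dom\cd=\Dom\dbar\cap\Dom\dbar^*.
\]
The manifold $X$ is Stein, and $|\varpi|^2$ is a bounded potential for its flat metric. By H\"ormander's theorem \cite{Hor65}, \cite{Dem82}, the $L^2$ $\dbar$-complex of $X$ is exact in positive degrees. Hence $\ker\cd=A^2(X,m)$, and $0$ is an isolated point of the spectrum of $\cd$. Let $P$ be the orthogonal projection onto $\ker\cd$. Let $\cg$ be the bounded self-adjoint operator that vanishes on $\ker\cd$ and inverts $\cd$ on the orthogonal complement. Put $\widetilde\Sigma:=\varpi^{-1}(\Sigma)$.

\begin{lemma}\label{L:Schatten}
If $\zeta\in C^\infty(Y)$ is real-valued and vanishes near $\widetilde\Sigma$, then $\zeta\cg\in\cs_p$ for some $p<\infty$.
\end{lemma}

\begin{proof}
By a partition of unity, we may assume that $\zeta$ is supported in one sheet over a ball on which (\ref{E:subelliptic}) holds. Let $Q_q$ be the projection onto forms of degree $q$. For $q\ge1$, the form $\zeta Q_q\cg v$ may be viewed as a form on $\Omega$ to which (\ref{E:subelliptic}) applies, and its $W^\varepsilon$ norm is at most $C\norm v$. For functions supported in a fixed ball of $\C^n$, the inclusion $W^\varepsilon\subset L^2$ is in $\cs_p$ when $p>2n/\varepsilon$. So $\zeta Q_q\cg\in\cs_p$ for $q\ge1$.

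For degree zero, let $u:=Q_0\cg v$ and $w:=Q_1\cg^2v$. Since $\cg=\cd\cg^2$, we have $u=\dbar^*w$. Therefore
\[
\norm{\zeta u}^2=\langle\dbar(\zeta^2u),w\rangle=\langle2u\,\dbar\zeta+\zeta\,\dbar u,\ \zeta w\rangle.
\]
The map $v\mapsto2u\,\dbar\zeta+\zeta\,\dbar u$ is bounded, and $v\mapsto\zeta w$ is in $\cs_p$. Thus $(\zeta Q_0\cg)^*(\zeta Q_0\cg)\in\cs_p$, which means that $\zeta Q_0\cg\in\cs_{2p}$.
\end{proof}

Nested cutoff functions, used as in the usual proofs of pseudolocality, now give trace class away from the diagonal.

\begin{lemma}\label{L:trace}
If $A$ and $B$ are disjoint compact subsets of $\overline X$ with $\widetilde\Sigma\subset A\cup B$, then $\one_BP\one_A$ is of trace class.
\end{lemma}

\begin{proof}
Choose a smooth function $\rho:Y\to[0,1]$ equal to $0$ near $A$ and to $1$ near $B$. Let $\zeta:=\tau\circ\rho$, where $\tau\in C_c^\infty(0,1)$ is real and equals $1$ on $[\frac14,\frac34]$. By Lemma \ref{L:Schatten}, $\zeta\cg\in\cs_p$ for some positive integer $p$.

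Put $k:=2p-1$, and choose disjoint closed intervals $I_1,\dots,I_k\subset[\frac14,\frac34]$, numbered from left to right. Let $\eta_j:=\tau_j\circ\rho$, where $\tau_j$ is smooth, equals $0$ to the left of $I_j$, and equals $1$ to the right of $I_j$. Multiplication by $\eta_j$ preserves $\Dom\cd$. The commutator $c_j:=[\cd,\eta_j]$ is multiplication by a bounded matrix function supported in $\rho^{-1}(I_j)$, so $c_j=c_j\zeta=\zeta c_j$. It sends functions to $(0,1)$-forms, so $Pc_jP=0$.

Let $\lambda$ run over a small circle $\Gamma$ about $0$, and write $R:=(\lambda-\cd)^{-1}$. Then
\[
P=\frac1{2\pi i}\oint_\Gamma R\,d\lambda,\qquad R=\lambda^{-1}P+\cg T,
\]
where $T:=\lambda R-I$ is bounded and commutes with $\cg$. Because $Pc_jP=0$,
\begin{equation}\label{E:block}
Rc_jR=\lambda^{-1}Pc_j(\zeta\cg)T+T(\zeta\cg)^*c_jR\in\cs_p,
\end{equation}
and this operator is continuous in $\lambda$ in the $\cs_p$ norm.

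Next, $\eta_jR-R\eta_j=-Rc_jR$ and $\eta_j\one_A=0$. Hence $\eta_jR\one_A=-Rc_jR\one_A$. We also have $\one_B=\one_B\eta_k$ and $c_j=c_j\eta_{j-1}$. Using these relations $k$ times gives
\[
\one_BR\one_A=-\one_B\,(Rc_kR)\,c_{k-1}\,(Rc_{k-2}R)\cdots c_2\,(Rc_1R)\,\one_A.
\]
There are $p$ factors of the form (\ref{E:block}). By H\"older's inequality for Schatten norms, the product is of trace class and is continuous in $\lambda$ in the trace norm. Integration over $\Gamma$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:Lefschetz}]
From now on $P$ acts on functions, where it is the integral operator with kernel $K$.

\smallskip
\textbf{1. A partition of $X$.} We claim that $X$ is a finite disjoint union of Borel sets $A_i$ such that, for all $i$ and $j$,
\begin{equation}\label{E:alternative}
\one_{A_j}P\one_{A_i}\in\cs_1\qquad\text{or}\qquad\one_{\sigma A_i}P\one_{A_j}\in\cs_1.
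\end{equation}
The cover is trivial near $\Sigma$, so $\widetilde\Sigma$ is the union of two disjoint compact sets interchanged by $\sigma$. If they are non-empty, collapse each of them to a point. This turns $\overline X$ into a compact metrizable space $X'$ on which $\sigma$ still has no fixed point. Choose a $\sigma$-invariant metric $d$ on $X'$, and $\delta>0$ with $d(t,\sigma t)\ge3\delta$ for all $t$.

Partition $X'$ into finitely many Borel sets $A_i'$ of diameter less than $\delta$, and let $A_i$ be their preimages in $X$. By the triangle inequality, the closure of $A'_j$ cannot meet the closures of both $A'_i$ and $\sigma A'_i$. Any two disjoint closed subsets of $X'$ can be enlarged to disjoint closed sets whose union contains the collapsed points. So Lemma \ref{L:trace} gives (\ref{E:alternative}).

\smallskip
\textbf{2. Two iterated integrals.} With the functions of Lemma \ref{L:generators}, define
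\[
\Phi(x,y):=\sum_l\varphi_l(x)\psi_l(y),\qquad H(x,y):=\Phi(x,y)\,K(y,x)\,K(\sigma x,y).
\]
The function $\Phi$ is bounded and holomorphic, with $\Phi(x,x)=1$ and $\Phi(x,\sigma x)=-1$. Reproduce $x\mapsto\Phi(x,y)K(\sigma x,y)$ at the point $y$, and reproduce $y\mapsto\Phi(x,y)K(y,x)$ at the point $\sigma x$. The results are
\begin{equation}\label{E:iterated}
\int_XH(x,y)\,dm(x)=\nu(y),\qquad\int_XH(x,y)\,dm(y)=-\nu(x).
\end{equation}

\smallskip
\textbf{3. Changing the order of integration.} Fix $i$ and $j$. The restriction of $H$ to $A_i\times A_j$ is the product of the kernels
\begin{align*}
T_1(x,y)&:=\one_{A_i}(x)\,K(\sigma x,y)\,\one_{A_j}(y),\\
T_2(y,x)&:=\one_{A_j}(y)\,\Phi(x,y)K(y,x)\,\one_{A_i}(x).
\end{align*}
These are square-integrable in each variable separately. They represent the bounded operators
\[
T_1f=(\one_{\sigma A_i}P\one_{A_j}f)\circ\sigma,\qquad T_2=\sum_l\psi_l\,\one_{A_j}P\one_{A_i}\,\varphi_l,
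\]
and their conjugate transposes represent the adjoints. By (\ref{E:alternative}), one of the two operators is of trace class. The argument is symmetric, so suppose it is $T_1$.

Write $T_1=\sum_r\lambda_r\langle\cdot,v_r\rangle u_r$, where $\{u_r\}$ and $\{v_r\}$ are orthonormal, $\lambda_r\ge0$ and $\sum\lambda_r<\infty$. The sums $\sum\lambda_r|u_r|$ and $\sum\lambda_r|v_r|$ are finite almost everywhere. Hence $T_1(x,y)=\sum\lambda_ru_r(x)\overline{v_r(y)}$, with convergence in $L^2$ of either variable for almost every value of the other. It follows that, almost everywhere,
\begin{align*}
\int_XT_1(x,y)T_2(y,x)\,dm(x)&=\sum_r\lambda_r\,(T_2u_r)(y)\,\overline{v_r(y)},\\
\int_XT_1(x,y)T_2(y,x)\,dm(y)&=\sum_r\lambda_r\,u_r(x)\,\overline{(T_2^*v_r)(x)}.
\end{align*}
Both series converge in $L^1(X,m)$, and both have integral $\sum_r\lambda_r\langle T_2u_r,v_r\rangle$.

Now sum over $i$ and $j$. By (\ref{E:iterated}), $\nu$ is integrable and $\int_X\nu\,dm=-\int_X\nu\,dm$.
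\end{proof}

\end{document}
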